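\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\D}{{\mathcal D}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[The equality case of the BMY inequality]
{Symplectic $4$-manifolds with one $1$-handle: the equality case of the Bogomolov-Miyaoka-Yau inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a symplectic version of Yau's characterization of $\C\P^2$. If a closed symplectic $4$-manifold has a handle decomposition with at most one $1$-handle and satisfies $c_1^2\geq 3c_2$, then it is $\C\P^2$. Thus a symplectic exotic $\C\P^2$ would need at least two $1$-handles and two $3$-handles, and the fillings in W. Chen's proposed construction of one cannot be built with a single $1$-handle. The proof uses the Kapustin-Witten equations for the group $PU(2,1)$. After a large perturbation by the symplectic form these equations have exactly one solution. We remove the perturbation in a compact family, and on the Bogomolov-Miyaoka-Yau line we arrive at a flat connection.
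\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A complex surface of general type satisfies the Bogomolov-Miyaoka-Yau inequality $c_1^2\leq 3c_2$, and in the case of equality it is a quotient of the ball \cite{Mi,Y}. The equality case is what solves Severi's problem, since it shows that a surface of general type cannot be homeomorphic to $\C\P^2$. It is a long-standing question whether there is a similar rigidity for symplectic $4$-manifolds, and in particular whether a symplectic exotic $\C\P^2$ exists. Chen \cite{C} has recently reduced the existence of such a manifold with a finite symplectic symmetry to a filling problem for $12$ contact $3$-manifolds.

In this paper we prove the rigidity, for all values of the Chern numbers, under an assumption on the number of $1$-handles. Manifolds are connected throughout. We write $e$ and $\sigma$ for the Euler characteristic and the signature, $\chi_h=(e+\sigma)/4$, and $K=-c_1(X)$.

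\begin{theorem}\label{main}
Let $(X,\omega)$ be a closed symplectic $4$-manifold which has a handle decomposition with at most one $1$-handle. Then either $X$ is diffeomorphic to $\C\P^2$, or
$$
c_1^2(X)<3c_2(X), \quad\mbox{that is,}\quad c_1^2(X)\leq 9\chi_h(X)-1.
$$
\end{theorem}

The handle decomposition is a smooth one, unrelated to $\omega$, and it may have any number of $2$-handles and $3$-handles. The bound is attained by $S^2\times S^2$.

\begin{corollary}\label{exotic}
Let $X$ be a closed symplectic $4$-manifold with $c_1^2\geq 3c_2$ which is not diffeomorphic to $\C\P^2$. Then every handle decomposition of every finite cover of $X$ has at least two $1$-handles and at least two $3$-handles. In particular, a symplectic exotic $\C\P^2$ cannot be obtained by attaching handles of index $\geq 2$ to a Mazur manifold, and its trisection genus is at least $7$.
\end{corollary}

To state the next consequence we recall the construction in \cite{C}. To each of $12$ weighted graphs $\Gamma$ there are attached an odd prime $p$, a contact manifold $(Y_\Gamma,\xi_{LM})$ and a surjection $\pi_1(Y_\Gamma)\to\Z_p$. Consider a strong symplectic filling $W_\Gamma$ such that
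\begin{itemize}
\item[(i)] the surjection extends over $\pi_1(W_\Gamma)$;
\item[(ii)] $H_1(W_\Gamma,\Q)=0$, and $H_2(Y_\Gamma,\Q)\to H_2(W_\Gamma,\Q)$ is an isomorphism.
\end{itemize}
By \cite[Theorem 1.1]{C}, the $p$-fold cover $\tilde W_\Gamma$ and a standard cap $\tilde P_\Gamma$ form a closed symplectic manifold $M_\Gamma$ with $e=3$, $\sigma=1$ and $K\cdot[\omega]>0$. If $\pi_1(W_\Gamma)=\Z_p$, then $M_\Gamma$ is an exotic $\C\P^2$ \cite[Corollary 4.6]{C}. Condition (i) requires at least one $1$-handle, so the simplest candidates are the fillings with exactly one. There are no such fillings.

\begin{corollary}\label{filling}
For each of the $12$ graphs $\Gamma$, every handle decomposition of a strong filling $W_\Gamma$ satisfying (i) and (ii) has at least two $1$-handles.
\end{corollary}

\begin{remark}
(1) The closest earlier results are those of Hom and Lidman \cite{HL} and of Yasui \cite{Ya}: a positive definite $4$-manifold with $b^+>1$ and without $1$-handles is not symplectic. This is a special case of Theorem \ref{main}. Feehan and Leness \cite{FL} have a program for proving the symplectic inequality by means of non-Abelian monopoles. Our equations are different from theirs. For recent constructions near the line $c_1^2=3c_2$, see \cite{B} for small exotic manifolds of signature zero, \cite{BSS} for Lefschetz fibrations on the line, and \cite{AP} for non-symplectic exotic copies of $\C\P^2$, conditional on an announced computation.

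(2) We do not settle the existence of a symplectic exotic $\C\P^2$, with or without symmetry. Theorem \ref{main} shows that any simply connected symplectic $4$-manifold with $c_1^2\geq 3c_2$, other than $\C\P^2$, would give a negative answer to the question whether closed simply connected $4$-manifolds can be built without $1$-handles \cite[Problem 4.18]{K}. It would do so even if one $1$-handle were allowed.
\end{remark}

Theorem \ref{main} is deduced from an existence theorem. Fix a metric and a vector field $V$ on $X$. Let $A$ be a unitary connection on a Hermitian bundle $E$, and let $\theta\in\Omega^1(E)$. Put
$$
\Phi=F_A+\theta\wedge\theta^*+\tr(\theta\wedge\theta^*)\,\mathrm{Id}_E,
$$
and consider the equations
\begin{equation}\label{KW}
\Phi^+=0,\qquad d_A^-\theta=0,\qquad d_A^*\theta+\theta(V)=0.
\end{equation}

\begin{theorem}\label{exist}
Let $(X,\omega)$ be a closed symplectic $4$-manifold which has a handle decomposition with at most one $1$-handle. Assume that $b^+\geq 2$, or that $b_2=1$ and $K\cdot[\omega]>0$. Then for a suitable metric and a suitable $V$, the equations \eqref{KW} have a solution on a rank $2$ bundle $E$ with $c_1(E)=c_1(X)$ and $c_2(E)\leq c_2(X)$.
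\end{theorem}

For $V=0$ and rank $2$, \eqref{KW} is a member of the Kapustin-Witten family of equations \cite{KW,GU}, written for the real group $PU(2,1)$. On a K\"ahler surface these become Simpson's equations for Higgs bundles (cf. \cite{LRT}), and the passage from Theorem \ref{exist} to Theorem \ref{main} is modeled on Simpson's proof of uniformization \cite{S}.

Simpson's existence theorem needs an integrable complex structure. We replace it by a degree argument with two ingredients. The first is a uniqueness theorem for a large perturbation by $\omega$, in the spirit of Taubes' theorem for the Seiberg-Witten equations \cite{T1}. The second is a bound on $\theta$. Equations of this type have no such bound in general, because solutions can diverge to $\Z_2$-harmonic $1$-forms \cite{T2}. However, the Chern-Weil identity that we need does not involve the last equation in \eqref{KW}, so $V$ is at our disposal. We take $V$ to be a large gradient, as in Witten's deformation \cite{W}, plus a rotation along the $1$-handle.

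Section 2 contains the Chern-Weil identity and the a priori estimates. In Section 3 we solve the equations with a large perturbation. In Section 4 we remove the perturbation and prove the results stated above.

\section{The equations and a priori estimates}

\subsection{Basic identities}
Let $E$ be a Hermitian bundle of rank $n=1$ or $2$. A {\bf configuration} is a pair $(A,\theta)$ of class $W^{1,p}$, where from now on $p>4$ is a fixed exponent. Gauge transformations are of class $W^{2,p}$. All inner products are real, and $\langle\xi,\xi'\rangle=-\tr(\xi\xi')$ on $\mathfrak u(E)$. The $L^2$ inner product and norm are $(\cdot,\cdot)$ and $\|\cdot\|$. We always write $u=|\theta|$. Set
$$
\mu=\mu(\theta)=\theta\wedge\theta^*,\qquad
\mu'(\theta,\chi)=\theta\wedge\chi^*+\chi\wedge\theta^*,\qquad
S\xi=\xi+\tr(\xi)\,\mathrm{Id}_E .
$$
In an orthonormal frame $\mu_{jk}=\theta_j\theta_k^*-\theta_k\theta_j^*$. The map $S$ is symmetric on $\mathfrak u(E)$, $S\geq 1$, and $\Phi=F_A+S\mu$. A $2$-form $F$ with values in $\mathfrak u(E)$ acts by $(F\cdot\theta)_k=\sum_jF_{jk}\theta_j$, and
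\begin{equation}\label{act}
\langle F\cdot\theta,\chi\rangle=-\tfrac12\langle F,\mu'(\theta,\chi)\rangle .
\end{equation}
The Bochner formula, and Stokes' theorem applied to $\theta^*\wedge d_A\theta$, give
\begin{align}
\|d_A\theta\|^2+\|d_A^*\theta\|^2&=\|\nabla_A\theta\|^2+\int\Ric(\theta,\theta)-(F_A,\mu),\label{boch}\\
\|d_A^+\theta\|^2-\|d_A^-\theta\|^2&=(F_A^+,\mu)-(F_A^-,\mu).\notag
\end{align}
Let $D_A$ be the elliptic operator $(d_A^*,\sqrt2\,d_A^-)$. Subtracting and polarizing, we obtain
\begin{equation}\label{weitz}
(D_A\theta,D_A\chi)=(\nabla_A\theta,\nabla_A\chi)+\int\Ric(\theta,\chi)-(F_A^+,\mu'(\theta,\chi)).
\end{equation}
Put $\D_A\theta=D_A\theta+(\theta(V),0)$. We shall study the perturbed equations
\begin{equation}\label{pert}
\Phi^+=P,\qquad \D_A\theta=U.
\end{equation}

Define $\kappa(E)=c_2(E)-\frac{n}{2(n+1)}c_1(E)^2$ and $\|\xi\|_S^2=(\xi,S^{-1}\xi)$.

\begin{lemma}\label{energy}
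Every configuration satisfies
$$
8\pi^2\kappa(E)=\|\Phi^-\|_S^2+2\|d_A^+\theta\|^2-\|\Phi^+\|_S^2-2\|d_A^-\theta\|^2 .
$$
Hence $\kappa(E)\geq0$ if \eqref{KW} has a solution on $E$. If in addition $\kappa(E)=0$, then $c_1(E)$ is pulled back from $H^2(\pi_1(X),\Z)$.
\end{lemma}

\begin{proof}
Consider the $U(n,1)$-connection
$\left(\begin{smallmatrix}A&\theta\\ \theta^*&0\end{smallmatrix}\right)$
on $E\oplus\C$. Since $\theta^*\wedge\theta=-\tr\mu$, its curvature is
$\left(\begin{smallmatrix}\Phi&d_A\theta\\ (d_A\theta)^*&0\end{smallmatrix}\right)$
modulo scalars. The trace-free part $\mathcal F$ of the curvature therefore satisfies
$$
\tr(\mathcal F\wedge\mathcal F)=\tr(\Phi\wedge S^{-1}\Phi)+2(d_A\theta)^*\wedge d_A\theta .
$$
By Chern-Weil theory the integral of the left side is $8\pi^2\kappa(E)$. This is the stated identity.

A solution of \eqref{KW} is smooth in a suitable gauge. If $\kappa(E)=0$, it has $\mathcal F=0$. The $PU(n,1)$-bundle associated to $E$ is then flat, so it is pulled back from $B\pi_1(X)$. The inclusion $U(n)\to PU(n,1)$ is a homotopy equivalence, so $E$ is pulled back as well.
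\end{proof}

\subsection{The choice of the metric and the vector field}
For a function $h$, put $d_h=d_A+dh\wedge$ and $d_h^*=d_A^*+\iota_{\nabla h}$. In the proof of Theorem \ref{exist}, the assumption on handles enters only through the next lemma.

\begin{lemma}\label{drift}
Suppose $(X,\omega)$ has a handle decomposition with at most one $1$-handle. Then there are an almost K\"ahler metric $g=\omega(\cdot,J\cdot)$, a function $h$, a vector field $Z$ and a constant $c>0$ such that
$$
c\left(\|\psi\|^2+\|\nabla_A\psi\|^2\right)\leq
\|d_h\psi\|^2+\|d_h^*\psi+\psi(Z)\|^2+2\|\psi\|\,\|d_h\psi\|+(F_A,\mu(\psi))
$$
for every $E$ and every configuration $(A,\psi)$.
\end{lemma}

\begin{proof}
After adding or cancelling pairs of handles, $X$ is obtained from a tubular neighborhood of a circle by attaching handles of index $\geq2$. The circle is isotropic. It therefore has a neighborhood symplectomorphic to a neighborhood of $S^1\times\{0\}$ in $(S^1\times\R^3,\,ds\wedge dx_1+dx_2\wedge dx_3)$. Choose $J$ so that $g$ is the flat product metric there.

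Put $\rho=|x|$. For a small $\rho_0$, there is a function $f$ on $X$ which equals $\rho^2/2$ on the tube $\{\rho\leq5\rho_0\}$, and whose critical points outside the tube are nondegenerate of index $\geq2$. Let $Z=\zeta(\rho)\partial_s$, where $0\leq\zeta\leq1$, $\zeta=1$ for $\rho\leq3\rho_0$, and $\zeta=0$ for $\rho\geq4\rho_0$. Then $\dv Z=0$ and $Z(f)=0$. We take $h=tf$ with $t$ large.

Cartan's formula gives the following identities on $1$-forms:
\begin{align*}
d_hd_h^*+d_h^*d_h&=d_Ad_A^*+d_A^*d_A+|\nabla h|^2-\tr\nabla^2h+2\nabla^2h,\\
(d_h\iota_Z+\iota_Zd_h)\psi&=\nabla_{A,Z}\psi+\psi(\nabla Z).
\end{align*}
Since $\dv Z=0$ and $|Z|\leq1$, the second one yields
$$
(d_h^*\psi,\psi(Z))\geq-\|\psi\|\,\|d_h\psi\|-\int|\nabla Z|\,|\psi|^2 .
$$
Combine this with the first identity and \eqref{boch}. The right side in the lemma is then at least $\|\nabla_A\psi\|^2+\int W|\psi|^2$, where $W$ is the smallest eigenvalue of
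$$
\left(|\nabla h|^2-\tr\nabla^2h-2|\nabla Z|\right)g+2\nabla^2h+\Ric+Z^\flat\otimes Z^\flat .
$$
For any Lipschitz vector field $Y$ and any function $v$, expanding $\|dv+vY^\flat\|^2\geq0$ gives $\|dv\|^2\geq\int(\dv Y-|Y|^2)v^2$. We shall find $Y$ with
\begin{equation}\label{hardy}
W+\dv Y-|Y|^2\geq\tfrac12 .
\end{equation}
Kato's inequality then gives $\|\nabla_A\psi\|^2+\int W|\psi|^2\geq\frac12\|\psi\|^2$. As $W$ is bounded, the lemma follows.

On $\{\rho\leq2\rho_0\}$ we have $W=t^2\rho^2-3t+1$ once $t\geq\frac12$. The term $1$ comes from $Z$. On this set take $Y=t(1-z^3)\sum x_i\partial_i$, where $z=\max(\rho/\rho_0-1,0)$. The left side of \eqref{hardy} is then at least
$$
1+(t^2\rho_0^2-3t)z^3-6tz^2\geq1-O(1/t).
$$

Now let $q$ be one of the other critical points of $f$, with Hessian eigenvalues $\lambda_1\leq\dots\leq\lambda_4$. Then $\lambda_2<0$. In normal coordinates which diagonalize the Hessian, let $y$ be $(1-\epsilon)\sum|\lambda_i|x_i\partial_i$ times a cutoff function equal to $1$ near $q$. Here $\epsilon\sum|\lambda_i|<|\lambda_2|$, and the support is so small that $|y|\leq(1-\epsilon/2)|\nabla f|$. Do this at every such $q$, let $y=0$ elsewhere, and put $Y=ty$ outside $\{\rho<2\rho_0\}$. There the left side of \eqref{hardy} is at least
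$$
c't^2|\nabla f|^2+tw-C,\qquad w=\dv y-\tr\nabla^2f+2\lambda_{\min}(\nabla^2f),
$$
where $c'>0$ and $C$ do not depend on $t$. The function $w$ is continuous, and $w(q)\geq2|\lambda_2|-\epsilon\sum|\lambda_i|>0$ at each $q$. So \eqref{hardy} holds for large $t$.
\end{proof}

For the rest of the paper we fix $g$, $J$, $h$ and $Z$ as in Lemma \ref{drift}, and we put $V=2\nabla h+Z$.

\begin{lemma}\label{apriori}
Let $(A,\theta)$ solve \eqref{pert} on a bundle of rank $1$ or $2$ with $\kappa(E)\leq\kappa_0$. Then
$$
\|\theta\|+\|\nabla_A\theta\|+\|\mu\|+\|F_A\|\leq C\left(1+\|P\|+\|U\|\right),
$$
where $C$ depends only on $\kappa_0$ and the fixed data. Moreover, $\sup|\theta|$ is bounded in terms of $\kappa_0$, $\sup|P|$ and $\sup|U|$.
\end{lemma}

\begin{proof}
By Lemma \ref{energy}, $\|\Phi\|+\|d_A\theta\|\leq C(1+\|P\|+\|U\|)$. Put $\psi=e^{-h}\theta$. Then
$$
d_h\psi=e^{-h}d_A\theta,\qquad d_h^*\psi+\psi(Z)=e^{-h}(d_A^*\theta+\theta(V)),
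$$
and
$$
\langle F_A,\mu(\psi)\rangle=e^{-2h}\langle\Phi-S\mu,\mu\rangle\leq\tfrac12e^{-2h}\left(|\Phi|^2-|\mu|^2\right).
$$
Lemma \ref{drift} now bounds $\theta$, $\nabla_A\theta$ and $\mu$, and hence also $F_A=\Phi-S\mu$.

For the last assertion, let $v=(1+u^2)^{1/2}$. We have $|D_A\theta|\leq Cv$ and
$$
-\langle F_A^+,\mu\rangle=\langle S\mu^+-P,\mu^+\rangle\geq-|P|^2/4 .
$$
Taking $\chi=v^{2q-2}\theta$ in \eqref{weitz}, with $q\geq1$, gives
$$
(2q-1)\int v^{2q-2}|dv|^2\leq C\int\left(v^{2q}+qv^{2q-1}|dv|\right).
$$
Thus $\|d(v^q)\|\leq Cq\|v^q\|$, and Moser iteration gives $\sup v\leq C\|v\|$.
\end{proof}

\section{The equations with a large symplectic perturbation}

In this section $E$ has rank $2$, $c_1(E)=c_1(X)$ and $c_2(E)\leq c_2(X)$. Constants do not depend on $E$ or on the parameter $r\geq1$ introduced below.

Let $T$ be the Hermitian bundle $(TX,J)$, and let $\tau\in\Omega^{1,0}(T)$ be the identity. Decompose $\theta=\alpha+\beta$ into forms of types $(1,0)$ and $(0,1)$. In unitary coordinates on a tangent space, write $\alpha=\sum a_jdz_j$ and $\beta=\sum b_jd\bar z_j$. We regard $a=(a_1,a_2)$ and $b=(b_1,b_2)$ as $2\times2$ matrices. Invariantly, $a\in\mathrm{Hom}(T,E)$ and $\alpha=a\tau$. Put
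$$
M=aa^*-bb^*,\qquad N=aa^*+bb^*=\tfrac12\textstyle\sum_j\theta_j\theta_j^*,\qquad
\nu=(a_1b_2^*-a_2b_1^*)\,dz_1\wedge dz_2 .
$$
A direct computation gives
\begin{equation}\label{muplus}
\mu^+=-i\omega M+\nu-\nu^* .
\end{equation}
In particular $\mu(\tau)^+=\mu_0$, where $\mu_0=-i\omega\,\mathrm{Id}$. Note that $S\mu_0=3\mu_0$.

We take $U=0$ and $P=3r\mu_0+P'$ in \eqref{pert}, where $\sup|P'|$ is bounded independently of $r$. With $\xi=\mu^+-r\mu_0$, the equations become
\begin{equation}\label{large}
F_A^++S\xi=P',\qquad\D_A\theta=0 .
\end{equation}
We shall twice use the following consequence of the H\"older and Sobolev inequalities. If a function $v$ vanishes outside a set of sufficiently small volume $\epsilon$, then
\begin{equation}\label{small}
\|v\|^2\leq C\epsilon^{1/2}\|dv\|^2 .
\end{equation}

\subsection{Improving the a priori estimate}
Lemma \ref{apriori} gives
\begin{equation}\label{crude}
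\|\theta\|+\|\nabla_A\theta\|+\|\mu\|\leq Cr .
\end{equation}
This allows $\theta$ to have size $r$, whereas the solution we want has size $\sqrt r$. The next lemma excludes the larger solutions.

\begin{lemma}\label{improve}
For large $r$, every solution of \eqref{large} satisfies $\|\xi\|^2\leq Cr^{4/3}$.
\end{lemma}

\begin{proof}
Put $\xi_0=\tr M-2r$, so that $\langle S\xi,\mu_0\rangle=6\xi_0$. Since
\begin{equation}\label{degree}
(F_A^+,\mu_0)=2\pi\,c_1(X)\cdot[\omega],
\end{equation}
the first equation gives $|\int\xi_0|\leq C$. The second gives $|D_A\theta|\leq Cu$. Let $\lambda=r^{2/3}$ and $w=\min(1,\lambda/u)$. We apply \eqref{weitz} with three choices of $\chi$.

First take $\chi=w\theta$. Then $|\chi|\leq\lambda$, $|\nabla_A\chi|\leq w|\nabla_A\theta|$ and $\langle\nabla_A\theta,\nabla_A\chi\rangle\geq0$. By \eqref{crude}, the left side of \eqref{weitz} and the Ricci term are $O(\lambda r)$. Also
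$$
-\langle F_A^+,\mu'(\theta,\chi)\rangle=2w\left(\langle S\xi,\xi\rangle+6r\xi_0-\langle P',\mu\rangle\right).
$$
It follows that
\begin{equation}\label{test1}
\int w\xi_0\leq C\lambda .
\end{equation}

Next take $\chi=(1-w)u^{-2}(\alpha-\beta)$. It vanishes where $u\leq\lambda$. Elsewhere $|\chi|\leq u^{-1}$ and $|\nabla_A\chi|\leq C(u^{-2}|\nabla_A\theta|+u^{-1})$. So \eqref{weitz} and \eqref{crude} give
\begin{equation}\label{test2}
|(S\xi,\mu'(\theta,\chi))|\leq C(1+r^2/\lambda^2).
\end{equation}
Differentiating \eqref{muplus} along $(e^sa,e^{-s}b)$ shows that $\mu'(\theta,\alpha-\beta)^+=-2i\omega N$. Let $N^\sharp=(\tr N)\mathrm{Id}-N$ be the adjugate of $N$. Since $\tr N=u^2/2$,
$$
\langle S\xi,\mu'(\theta,\alpha-\beta)\rangle=4\tr\big((M-r+\xi_0)N\big)
=2u^2(2\xi_0+r)-4\tr(MN^\sharp).
$$
We have $-N\leq M\leq N$ and $N^\sharp\geq0$, so $|\tr(MN^\sharp)|\leq2\det N$. By the Cauchy-Binet formula,
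$$
8\det N=2\sum_{j<k}\left(|\theta_j|^2|\theta_k|^2-|\theta_j^*\theta_k|^2\right)\leq\sum_{j<k}|\mu_{jk}|^2=|\mu|^2 .
$$
Hence \eqref{test2} and \eqref{crude} yield $\int(1-w)(2\xi_0+r)\leq C(1+r^2/\lambda^2)$. Together with \eqref{test1} and $|\int\xi_0|\leq C$, this gives
$$
r\int(1-w)\leq C(\lambda+r^2/\lambda^2)\leq Cr^{2/3}.
$$
Therefore $\Vol\{u>2\lambda\}\leq Cr^{-1/3}$. Applying \eqref{small} to $v=\max(u-2\lambda,0)$, we get
$$
\|\theta\|^2\leq Cr^{4/3}+Cr^{-1/6}\|\nabla_A\theta\|^2 .
$$

Finally, $\chi=\theta$ gives $\|\nabla_A\theta\|^2+\|\xi\|^2\leq C(\|\theta\|^2+r)$. The last two inequalities prove the lemma.
\end{proof}

\begin{lemma}\label{algebra}
There is an $\epsilon_0>0$ with the following property. At a point where $|\xi|\leq\epsilon_0r$, one has $u^2\leq5r$ and $a=\sqrt r\,k(1+s)$, where $k:T\to E$ is unitary, $s$ is Hermitian, $1+s>0$, and
$$
|s|+|b|/\sqrt r\leq C|\xi|/r .
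$$
\end{lemma}

\begin{proof}
By scaling we may take $r=1$. By \eqref{muplus}, $aa^*=1+bb^*+O(|\xi|)$, so $a^{-1}$ exists and is bounded. The coefficient of $\nu$ is
$a\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)b^*$,
and it is $O(|\xi|)$. Hence $b=O(|\xi|)$ and $aa^*=1+O(|\xi|)$. Now take the polar decomposition of $a$.
\end{proof}

Write $\Omega=\{|\xi|>\epsilon_0r\}$. By Lemma \ref{improve}, solutions of \eqref{large} satisfy
\begin{equation}\label{bad}
\Vol(\Omega)\leq Cr^{-2/3}.
\end{equation}

\subsection{The canonical solution}
The complexified symbol of $\D$ annihilates $\Lambda^{1,0}\otimes\Lambda^{1,0}$. It maps $\Lambda^{0,1}\otimes\Lambda^{1,0}$ onto $(\Lambda^0\oplus\Lambda^-)\otimes\C$ by $\sqrt2$ times an isometry. So the untwisted operator $\D$ restricts to a Cauchy-Riemann operator on $\Lambda^{1,0}$. This is the $(0,1)$-part of a unique unitary connection. Let $B$ be the dual connection on $T$, and let $\nabla'$ be the connection on $\Lambda^1\otimes E$ induced by $B$ and $A$. It is metric and preserves types, and
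$$
|\D_A\alpha|^2=2|(\nabla')^{0,1}\alpha|^2 .
$$
When $(E,A)=(T,B)$ we have $\nabla'\tau=0$, and hence $\D_B\tau=0$.

Put $\Psi=F_B^+$. Fix a smooth function $\phi$ which is $1$ on $[0,5]$ and $0$ on $[6,\infty)$, and define
\begin{equation}\label{Pstar}
P_*=\phi(u^2/r)\,r^{-1}a\Psi a^* .
\end{equation}
This is a gauge equivariant function of $\theta$, bounded independently of $r$. The pair $(B,\sqrt r\,\tau)$ solves \eqref{large} with $P'=P_*$. We call it the {\bf canonical solution}.

\begin{lemma}\label{coercive}
There is an $\epsilon_1>0$ such that, for large $r$, every configuration with $\Vol(\Omega)\leq\epsilon_1$ satisfies
$$
\|\D_A\theta\|^2+2(F_A^++S\xi-P_*,\xi)\geq\tfrac12\|\nabla'\theta\|^2+\|\xi\|^2 .
$$
\end{lemma}

\begin{proof}
By \eqref{act} and \eqref{weitz},
\begin{equation}\label{square}
\D_A^*\D_A\theta=(\nabla')^*\nabla'\theta+2F_A^+\cdot\theta+Z_1\nabla'\theta+Z_0\theta,
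\end{equation}
where $Z_0$ and $Z_1$ are fixed tensors on $X$ which act only on the form indices. Since $d\omega=0$, the operator $2\bar\partial^*\bar\partial-\nabla^*\nabla$ on sections of a Hermitian bundle with connection has order zero. Apply this to $\Lambda^{1,0}\otimes E$. It shows that $Z_1\nabla'\alpha$ has no $(1,0)$-component. Next apply \eqref{square} to $(T,B,\tau)$. This gives $Z_0\tau=-2\Psi\cdot\tau$, and hence $Z_0\alpha=-2a(\Psi\cdot\tau)$.

Now write $\|\D_A\theta\|^2=(\D_A^*\D_A\alpha,\alpha+2\beta)+(\D_A^*\D_A\beta,\beta)$. We obtain
$$
\|\D_A\theta\|^2=\|\nabla'\theta\|^2-2(F_A^+,\mu)-2(a(\Psi\cdot\tau),\alpha+2\beta)+\mathcal E,
$$
where $|\mathcal E|\leq C(\|\beta\|\,\|\nabla'\theta\|+\|\beta\|^2)$. By \eqref{degree}, $(F_A^+,\mu)=(F_A^+,\xi)+r(\Psi,\mu_0)$. So the left side in the lemma equals
\begin{equation}\label{expand}
\|\nabla'\theta\|^2+2(S\xi,\xi)-2\int R+\mathcal E,
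\end{equation}
where
$$
R=\langle P_*,\xi\rangle+r\langle\Psi,\mu_0\rangle+\langle a(\Psi\cdot\tau),\alpha+2\beta\rangle .
$$

We claim that $|R|+|\beta|^2\leq C|\xi|^2/r$ outside $\Omega$. By scaling and gauge invariance we may take $r=1$ and $k=1$ in Lemma \ref{algebra}. Then $\theta=\tau+\chi$, where $\chi=s\tau+\beta=O(|\xi|)$. By \eqref{act}, up to errors $O(|\chi|^2)$ the three terms of $R$ are
$$
-2\langle\Psi\cdot\tau,\chi\rangle,\qquad
-\langle\Psi\cdot\tau,\tau\rangle,\qquad
\langle\Psi\cdot\tau,\tau\rangle+2\langle\Psi\cdot\tau,\chi\rangle .
$$
Their sum is zero, which proves the claim.

Let $v=\max(u-3\sqrt r,0)$. It vanishes outside $\Omega$. On $\Omega$ we have
$$
|R|+|\beta|^2\leq C(|\xi|+r+u^2)\leq C(|\xi|^2/r+v^2).
$$
By \eqref{small} and Kato's inequality,
$$
\int\left(|R|+|\beta|^2\right)\leq Cr^{-1}\|\xi\|^2+C\epsilon_1^{1/2}\|\nabla'\theta\|^2 .
$$
For small $\epsilon_1$ and large $r$, the lemma now follows from \eqref{expand}.
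\end{proof}

Up to a compact operator, the linearized equations together with a gauge fixing condition are the direct sum of $(d_A^*,d_A^+)$ on $\Omega^1(\mathfrak u(E))$ and $D_A$ on $\Omega^1(E)$. By the index theorem the real indices of these operators are
$$
8c_2(E)-2c_1(E)^2-2(e+\sigma)\quad\mbox{and}\quad2c_1(E)^2-4c_2(E)-2(e-\sigma).
$$
The virtual dimension of the moduli space is therefore
\begin{equation}\label{index}
4\left(c_2(E)-c_2(X)\right).
\end{equation}

\begin{theorem}\label{unique}
Let $r$ be large and $P'=P_*$. Up to isomorphism, the canonical solution is the only solution of \eqref{large} on any of the bundles $E$. The linearized equations at the canonical solution are surjective.
\end{theorem}

\begin{proof}
By \eqref{bad}, Lemma \ref{coercive} applies to any solution. It gives $\xi=0$ and $\nabla'\theta=0$. By Lemma \ref{algebra}, $\beta=0$ and $a/\sqrt r$ is a unitary isomorphism $T\to E$. This isomorphism is parallel, so it identifies $(A,\theta)$ with $(B,\sqrt r\,\tau)$.

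Let $(\dot A,\dot\theta)$ solve the linearized equations. Apply Lemma \ref{coercive} to the configuration $(B+\epsilon\dot A,\sqrt r\,\tau+\epsilon\dot\theta)$. The left side is $O(\epsilon^3)$, so the first variations of $\xi$ and $\nabla'\theta$ vanish. By \eqref{muplus}, the first of these conditions says that $\dot\theta=\gamma\tau$ for a section $\gamma$ of $\mathfrak u(T)$. The second says that $\sqrt r\,\dot A=-\nabla_B\gamma$. Thus $(\dot A,\dot\theta)$ is an infinitesimal gauge transformation. The stabilizer is trivial, and the index is zero by \eqref{index}. Hence the cokernel is zero.
\end{proof}

\section{From the symplectic form to a flat connection}

We now assume the hypotheses of Theorem \ref{exist}. For $j\geq0$, let $E_j$ be the rank $2$ bundle with $c_1(E_j)=c_1(X)$ and $c_2(E_j)=c_2(X)-j$. A configuration is {\bf reducible} if some nonzero parallel orthogonal projection annihilates $\theta$. This means that $\theta=0$, or that there is a parallel splitting $E=L_1\oplus L_2$ with $\theta\in\Omega^1(L_1)$. An irreducible configuration has trivial stabilizer.

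\subsection{A path of perturbations without reducible solutions}

\begin{lemma}\label{path}
There are a large $r$ and a smooth path $P_t$, $0\leq t\leq1$, of gauge equivariant perturbations with the following properties.
\begin{itemize}
\item[(1)] $P_0=0$ and $P_1=3r\mu_0+P_*$.
\item[(2)] $\sup|P_t|$ is bounded uniformly over all $t$ and all configurations.
\item[(3)] For $t>0$, the equations \eqref{pert} with $(P,U)=(P_t,0)$ have no reducible solution on any $E_j$.
\end{itemize}
\end{lemma}

\begin{proof}
We construct a piecewise smooth path, which can then be reparametrized. Its last segment is $3r\mu_0+sP_*$, $0\leq s\leq1$. By \eqref{bad} and Lemma \ref{algebra}, along this segment $a$ is invertible at some point of $X$. So the solutions are irreducible. It remains to join $0$ to $3r\mu_0$.

\vspace{1mm}
{\it Case 1: $b^+\geq2$.} We use $P=-i\eta\,\mathrm{Id}$, where $\eta$ lies in the space $\mathcal H^+$ of self-dual harmonic forms. If $\theta=0$, then $2\eta=i\tr F_A^+$. If $\theta\in\Omega^1(L_1)$, then
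$$
iF_{L_1}^++2i\mu^+=\eta,\qquad iF_{L_2}^++i\mu^+=\eta,
$$
and so $\eta=2iF_{L_2}^+-iF_{L_1}^+$. In both cases $\eta$ lies in the projection of $\pi H^2(X,\Z)$ to $\mathcal H^+$. This is a countable set. Choose $r$ so that $3r\omega$ is not in it. Since $\dim\mathcal H^+\geq2$, there is a broken line from $0$ to $3r\omega$ which meets this set only at its starting point.

\vspace{1mm}
{\it Case 2: $b_2=1$ and $K\cdot[\omega]>0$.} Here the countable set cannot be avoided, and we use a perturbation which acts differently on $L_1$ and $L_2$. Put $v=\int\omega^2$, and choose $r$ so that $3rv\notin2\pi[\omega]\cdot H^2(X,\Z)$. Let $q$ be the average of $\tr N/(1+u^2)$ over $X$, and put
$$
Q=\frac{N^\sharp}{(1+u^2)\,\ell(q)} .
$$
Here $\ell\geq\delta/2$ is a smooth function with $\ell(q)=q$ for $q\geq\delta$, and $\delta>0$ is chosen below. We use
$$
P=-i\omega\,(x\,\mathrm{Id}+yQ),
$$
where $(x,y)$ runs along straight segments from $(0,0)$ to $(0,3r/2)$, and then to $(3r,0)$.

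A solution with $\theta=0$ would give $-2\pi K\cdot[\omega]=2xv\geq0$, which is false. Suppose now that $\theta\in\Omega^1(L_1)$. Then $Q$ vanishes on $L_1$, and on $L_2$ it is a function with average $\bar Q=q/\ell(q)\geq0$. Put $d_k=2\pi c_1(L_k)\cdot[\omega]$ and $I=\int i\mu\wedge\omega$. Integrating the curvature equation against $\omega$ gives
\begin{equation}\label{walls}
d_1+2I=xv,\qquad d_2+I=(x+y\bar Q)v .
\end{equation}
Since $d_1+d_2=-2\pi K\cdot[\omega]$, we obtain
\begin{equation}\label{lower}
2\int\tr N\geq I\geq\tfrac{2\pi}{3}K\cdot[\omega]>0 .
\end{equation}

The restriction of $(A,\theta)$ to $L_1$ solves the rank $1$ equations \eqref{pert} with $P=-ix\omega$ and $U=0$. The intersection form is positive definite, so $\kappa(L_1)=-c_1(L_1)^2/4\leq0$. By Lemma \ref{apriori}, $\sup u$ is bounded by a constant which depends on $r$ but not on $\delta$. Then \eqref{lower} gives a positive lower bound for $q$ which does not depend on $\delta$. We take $\delta$ to be this bound, so that $\bar Q=1$.

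On the first segment $x=0$. Lemma \ref{energy}, applied to $L_1$, shows that $c_1(L_1)$ is torsion. Then $I=0$ by \eqref{walls}, which contradicts \eqref{lower}. On the second segment \eqref{walls} gives $2d_2-d_1=(x+2y)v=3rv$, which contradicts the choice of $r$.
\end{proof}

\subsection{Compactness and transversality}
For transversality we use a simple form of the holonomy perturbations familiar from instanton theory. Let $k(x,y)$ be a smooth complex function on $X\times X$, supported where the distance is less than the injectivity radius. Put
$$
(\mathcal Ks)(x)=\int k(x,y)\,\Pi_{xy}s(y)\,dy,
$$
where $\Pi_{xy}$ is $A$-parallel transport along the short geodesic from $y$ to $x$. A {\bf test section} is a section of the form
$$
s=\mathcal K_1\cdots\mathcal K_l\left(\theta(Y)/\sqrt{1+u^2}\right),
$$
where $l\geq0$ and $Y$ is a complex vector field. An {\bf auxiliary perturbation} is a finite sum of terms
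$$
P=\varphi(t)\,\eta\otimes(s_1s_2^*-s_2s_1^*),\qquad U=\varphi(t)\,\eta'\otimes s_1 .
$$
Here the $s_i$ are test sections, $\eta\in\Omega^+$, $\eta'\in(\Omega^0\oplus\Omega^-)\otimes\C$, and $\varphi$ has compact support in $(0,1)$.

The auxiliary perturbations and the $P_t$ are defined on every $E_j$ and have the following properties.
\begin{itemize}
\item[(a)] They are gauge equivariant, and they are smooth functions of $(A,\theta)$ in the $C^0$ topology. So their derivatives are compact operators $W^{1,p}\to L^p$.
\item[(b)] Each is bounded in $L^\infty$, uniformly over all configurations.
\item[(c)] If configurations converge uniformly on compact subsets of the complement of a finite set, then the perturbations converge almost everywhere.
\end{itemize}
For (c), note that if $x$ is not in the finite set, then the geodesic from $y$ to $x$ misses this set for almost every $y$. Then apply dominated convergence.

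\begin{lemma}\label{dense}
At an irreducible configuration and any $t\in(0,1)$, the values of the auxiliary perturbations are dense in the space of pairs $(P,U)$ of class $L^p$.
\end{lemma}

\begin{proof}
Let $E'_x\subset E_x$ be the span of the values at $x$ of all test sections. It contains the image of $\theta_x$. Letting a kernel concentrate at $(x,y)$ shows that $\Pi_{xy}E'_y\subset E'_x$ for nearby points $x$ and $y$. So $E'$ is a parallel subbundle, and $E'=E$ by irreducibility. Test sections are continuous, and the forms $\eta$ and $\eta'$ are arbitrary. The lemma follows by a partition of unity.
\end{proof}

\begin{lemma}\label{compact}
Fix a finite dimensional space of auxiliary perturbations. Let $(A_i,\theta_i)$ be solutions on $E_j$, with perturbations $P_{t_i}$ plus a bounded sequence in this space. Then a subsequence has one of the following properties, modulo gauge transformations.
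\begin{itemize}
\item[(1)] It converges in $W^{1,p}$ to a solution on $E_j$.
\item[(2)] It converges away from a finite set to a solution on $E_{j'}$, where $j'>j$.
\end{itemize}
The limit solves the equations with the limiting perturbation. It is reducible if all the $(A_i,\theta_i)$ are.
\end{lemma}

\begin{proof}
By (b) and Lemma \ref{apriori}, $\theta_i$ and $F_{A_i}^+$ are bounded in $L^\infty$, and $\nabla_{A_i}\theta_i$ and $F_{A_i}$ are bounded in $L^2$. The argument is now the one for instantons \cite[Section 4.4]{DK}.

Pass to a subsequence for which the perturbation parameters and the measures $|F_{A_i}|^2$ converge. Outside a finite set of atoms of the limit measure, each point has a neighborhood on which the curvature is small in $L^2$. There Uhlenbeck's theorem \cite{U1} provides Coulomb gauges with connection forms small in $W^{1,2}$. The bound on $F_{A_i}^+$ and the equation for $\theta_i$ then bound $(A_i,\theta_i)$ in $W^{1,p}_{loc}$. A subsequence converges locally uniformly. By (b), (c) and ellipticity, it converges in $W^{1,p}_{loc}$ to a solution. If the finite set is empty, we have (1).

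Otherwise we use the removable singularities theorem of \cite[Theorem 2.1]{U2}. It says that a $W^{1,2}_{loc}$ connection on a punctured $4$-ball, with curvature small in $L^2$, is gauge equivalent to a $W^{1,2}$ connection on the ball. Put this extension in Coulomb gauge. It is of class $W^{1,p}$, because $F_A^+$ is bounded. The form $\theta$ is bounded and $\nabla_A\theta\in L^2$. So $\theta$ solves its equation weakly across the puncture, and it is also of class $W^{1,p}$.

The extended bundle $E'$ has the same first Chern class. In the formula
$$
8\pi^2(c_2-\tfrac12c_1^2)=\|F_A^-\|^2-\|F_A^+\|^2,
$$
the last term converges, while a positive amount of $\|F_A^-\|^2$ is lost at the atoms. Hence $c_2(E')<c_2(E_j)$.

Finally, parallel projections annihilating $\theta_i$ have a subsequence converging to a parallel projection annihilating $\theta$. The limit extends over the punctures.
\end{proof}

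\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{exist}]
Suppose that \eqref{KW} has no solution on any $E_j$. Let $\mathcal M_j$ be the space of gauge equivalence classes of triples $(t,A,\theta)$ which solve \eqref{pert} on $E_j$, with perturbation $P_t$ plus a small auxiliary perturbation. We start with the auxiliary perturbation equal to zero.

By Lemma \ref{energy} and (b), $\mathcal M_j$ is empty for $j$ above a fixed bound. There are no solutions at $t=0$. So by Lemma \ref{path} there are no reducible solutions at all. By Lemma \ref{compact}, this remains true after a sufficiently small change of the auxiliary perturbation within any finite dimensional space. The same holds for the property that $\mathcal M_{j'}$ is empty for all $j'>j$.

Assume that this property holds for a given $j$. Then $\mathcal M_j$ is compact, by Lemma \ref{compact}. At $t=1$ the linearized equations are surjective, by Theorem \ref{unique}. By Lemma \ref{dense} and compactness, finitely many auxiliary perturbations span the cokernels at all the other points of $\mathcal M_j$. By Lemma \ref{compact}, they still do so after a small change of the perturbation within their span. Sard's theorem then gives an arbitrarily small change after which $\mathcal M_j$ is cut out transversely. By \eqref{index} its dimension is $1-4j$. It is therefore empty if $j>0$.

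By downward induction on $j$, we reach a perturbation for which $\mathcal M_0$ is a compact $1$-manifold. Auxiliary perturbations vanish at $t=0$ and $t=1$. So the boundary of $\mathcal M_0$ has no point over $t=0$, and by Theorem \ref{unique} it has exactly one point over $t=1$. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume that $c_1^2(X)\geq3c_2(X)$. The group $\pi_1(X)$ is cyclic, so $b_1\leq1$ and $c_2(X)=2-2b_1+b_2>0$. Hence $c_1^2(X)>0$.

Suppose first that $b^+=1$. Since $1-b_1+b^+$ is even, $b_1=0$. Then $c_1^2=9-b^-$ and $3c_2=9+3b^-$, so $b_2=1$ and $K\cdot[\omega]\neq0$. A closed symplectic $4$-manifold with $K\cdot[\omega]<0$ is rational or ruled \cite{L,OO}. So if $K\cdot[\omega]<0$, then $X$ is diffeomorphic to $\C\P^2$.

In all remaining cases Theorem \ref{exist} applies. It gives a solution of \eqref{KW} on a bundle $E$ with $c_1(E)=c_1(X)$ and
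$$
\kappa(E)\leq c_2(X)-\tfrac13c_1^2(X)\leq0 .
$$
By Lemma \ref{energy}, $\kappa(E)=0$ and $c_1(X)$ is pulled back from $H^2(\pi_1(X),\Z)$. This group is finite, because $\pi_1(X)$ is cyclic. Hence $c_1^2(X)=0$, which is a contradiction.

The two forms of the inequality are equivalent, since $3c_2-c_1^2=4(9\chi_h-c_1^2)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{exotic}]
A finite cover of $X$ is symplectic and satisfies $c_1^2\geq3c_2$. It is not $\C\P^2$, because the integer $\chi_h$ is multiplicative under covers. Apply Theorem \ref{main} to a handle decomposition of the cover and to its dual. The statement about Mazur manifolds follows, since these have a single $1$-handle.

A $(g;k_1,k_2,k_3)$-trisection gives, for each $i$, a handle decomposition with $k_i$ $1$-handles, and $e=2+g-k_1-k_2-k_3$ (cf. \cite{GK}). For a symplectic exotic $\C\P^2$ we have $e=3$ and $k_i\geq2$. Hence $g\geq7$.
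\end{proof}

\begin{proof}[Proof of Corollary \ref{filling}]
Suppose that $W_\Gamma$ has a handle decomposition with at most one $1$-handle. By (i), $W_\Gamma$ is obtained from $S^1\times B^3$ by attaching handles of index $\geq2$. The preimage of $S^1\times B^3$ in $\tilde W_\Gamma$ is connected, so $\tilde W_\Gamma$ has the same description.

The cap $\tilde P_\Gamma$ is the union of three $4$-balls and $\tilde S\times D^2$, where $\tilde S$ is a compact surface and the gluing is along $\partial\tilde S\times D^2$ \cite[proof of Lemma 4.4]{C}. So it is built from handles of index $\leq2$. Turned upside down, it is attached to $\tilde W_\Gamma$ by handles of index $\geq2$.

Thus $M_\Gamma$ has a handle decomposition with one $1$-handle. It has $c_1^2=3c_2=9$ and $K\cdot[\omega]>0$. The proof of Theorem \ref{main} shows that there is no such manifold.
\end{proof}

\end{document}
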